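# The Euler Number of Singular Moduli Spaces and the Casson–Lescop Invariant

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Mathai-Quillen formalism suggests that the Casson invariant of a three-manifold is the Euler number of its moduli space of flat connections. We prove a corrected form of this statement which allows for arbitrary singularities and reducible connections. The results are: a localization theorem expressing the regularized Euler number as a weighted Euler characteristic, for any compact gauge group; a Casson invariant for every $U(2)$ bundle over every closed oriented three-manifold, defined without perturbations; and its evaluation in terms of Lescop's invariant whenever $b_1>0$, the trivial bundle included.

**Contents**

1. Introduction
2. The Regularized Euler Number of a Singular Zero Locus
3. The Euler Number of $\mathcal A/\mathcal G$ and Flat Connections
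4. Non-abelian Monopoles and the Lescop Invariant

## 1 Introduction

Taubes [1] showed that the Casson invariant of a homology sphere is half of a signed count of perturbed flat connections. Atiyah and Jeffrey [2] recognized this count as a regularized Euler number of $\mathcal A/\mathcal G$. Blau and Thompson [3,4] then argued, by a formal functional integral, that it is the Euler characteristic $\chi(\mathcal M)$ of the moduli space of flat connections. They proposed $\chi(\mathcal M)$ as the Casson invariant of a general three-manifold $M$.

Their calculation assumes that $\mathcal M$ is smooth and contains no reducible connections. On the trivial bundle with $b_1(M)>0$, however, there are whole tori of reducibles, which cannot simply be removed [5]. Lescop [6] has meanwhile extended the Casson–Walker invariant [7] to an invariant $\lambda(M)$ of all closed oriented three-manifolds by a surgery formula. Physical arguments relate it to the gauge theory partition function [8,9,10]. It is not a fixed multiple of $\chi(\mathcal M)$, as the examples of section 3.3 show.

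I will show that the proposal becomes correct once each point of $\mathcal M$ is counted with a multiplicity $\nu$. This multiplicity is built from a real Milnor fibre of the Chern-Simons functional and, at reducibles, from a rho invariant. For any $U(2)$ bundle $E$ the number
$$Z(M,E)=\int_{\mathcal M}\nu\,d\chi$$
is a topological invariant, and it reduces to Taubes' count for homology spheres.

Call $E$ *odd* if $c_1(E)$ has odd pairing with some closed oriented surface, and *even* otherwise. The trivial bundle is even. Let $\tau$ be the order of the torsion subgroup of $H_1(M)$. The main result (Theorem 3) is that for $b_1(M)>0$
$$
Z(M,E)=\begin{cases}
2\sum_{\mathfrak t}SW(\mathfrak t)=\pm2\lambda(M), & b_1\ge2,\ \text{any }E,\\
-2\lambda(M)+\tau/3, & b_1=1,\ E\text{ even},\\
-2\lambda(M)-\tau/6, & b_1=1,\ E\text{ odd}.
\end{cases}\tag{1.1}
$$
Here $SW(\mathfrak t)$ are the Seiberg-Witten invariants, with the sign convention of section 4.1.

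The closest earlier result is due to Poudel [11], who used Floer's exact triangle to relate $\lambda(M)$ to the count on certain odd bundles. These carry no reducible flat connections. Equation (1.1) includes the independence of the odd bundle that is conjectured in [11]. Counts corrected for reducibles exist for rational homology spheres [7,12] and, in higher rank, for integral homology spheres [13,14]. A programme for general three-manifolds was announced in [15]. I know of no earlier count on the trivial bundle with $b_1>0$ that has been identified with $\lambda(M)$.

Two things are not done here. No functional measure is constructed, so "regularized Euler number" means the count of zeros after perturbation. Also, for rational homology spheres with $H_1\neq0$, I define $Z$ but do not identify it with Walker's invariant (compare the conjecture in [12]).

There are three further sections, each opening with the background it needs. Section 2 proves the localization theorem. Section 3 defines $Z(M,E)$ and computes examples. Section 4 proves (1.1) by applying the localization theorem to a loop of non-abelian monopole equations.

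Several ideas are borrowed. The function $\nu$ is a real, equivariant analogue of Behrend's function [16]; see [17] for stabilizers and [18] for $SL(2,\mathbf C)$ connections. The operators $T_V$ below come from tom Dieck's Euler ring [19], whose connection with Casson invariants is noted in [14]. Comparing instantons with abelian monopoles through non-abelian ones is the idea of Pidstrigach and Tyurin [20,21]; for three dimensions see [22,23]. Loops of equations with non-zero spectral flow were used for another purpose in [24].

## 2 The Regularized Euler Number of a Singular Zero Locus

Section 2.1 recalls Euler integration and adapts it to group actions. Section 2.2 defines the multiplicity $\nu$ in gauge theory. Section 2.3 shows that its integral is invariant under deformations.

### 2.1 The Euler number of a finite dimensional critical set

"Definable" will mean globally subanalytic. We write $\chi$ for the additive Euler characteristic, which is $(-1)^d$ on an open $d$-cell. A constructible function is a finite real combination $\phi=\sum a_i1_{C_i}$ of indicator functions of definable sets. Its integral $\int\phi\,d\chi=\sum a_i\chi(C_i)$ satisfies Fubini's theorem.

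For a continuous definable function $F$, put
$$\Phi_F\phi(x)=\phi(x)-\int_{\{|y-x|\le r,\ F(y)=F(x)-\delta\}}\phi\,d\chi,\qquad 0<\delta\ll r\ll1.\tag{2.1}$$
If $C$ is closed, $\Phi_F1_C(x)$ is the Euler characteristic of the stalk at $x$ of the local cohomology of $C$ with supports in $\{F\ge F(x)\}$. It is therefore preserved by all homeomorphisms respecting $C$ and $F$, and $\Phi$ commutes with proper push-forward [25].

If $C$ is a convex polyhedron and $F$ is affine, $\Phi_F1_C$ is the indicator function of the face on which $F$ is minimal. Definable functions can be triangulated [26]. Hence $\Phi_F\phi$ is constructible, and for $\phi$ of compact support
$$\int\Phi_F\phi\,d\chi=\int\phi\,d\chi.\tag{2.2}$$
For an analytic function $F$ on a closed manifold $X$ this gives
$$\chi(X)=\int_{\{dF=0\}}\Phi_F1\,d\chi.\tag{2.3}$$
This is the Poincaré-Hopf formula that we wish to carry over to $\mathcal A/\mathcal G$.

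Let a compact Lie group $\Gamma$ act orthogonally on a vector space $K$. Let $w$ be a conjugation invariant real function on the closed subgroups of $\Gamma$; only its values on isotropy groups will matter. It defines a constructible function $\phi_w(u)=w(\Gamma_u)$ on $K/\Gamma$. For an invariant definable germ $F$ at $0$, set
$$\nu(F,w)=\Phi_F\phi_w(0),\tag{2.4}$$
computed on $K/\Gamma$.

The function $\phi_w$ is a combination of indicators of the closed sets on which $\Gamma_u$ contains a conjugate of a given subgroup. So $\nu(F,w)$ is invariant under equivariant homeomorphisms. If $F$ is $C^1$, then $\Phi_F\phi_w$ vanishes at non-critical orbits, since there $F$ is the coordinate along an invariant flow.

For a representation $V$ define
$$(T_Vw)(L)=\int_{V/L}w(L_v)\,d\chi(v).\tag{2.5}$$
By Fubini's theorem $T_{V\oplus V'}=T_VT_{V'}$. If $V$ is complex, $(T_Vw)(L)-w(L)$ involves only subgroups that fix a strictly larger subspace of $V$ than $L$ does. Thus $T_V-1$ is nilpotent, and real powers $T_V^n$ are defined and are polynomial in $n$. For real $V$ we have $T_V^2=T_{V\otimes\mathbf C}$, so $T_V$ is always invertible.

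For example, let $U(1)$ act on $\mathbf C$ with kernel $L_0$. Since $\chi(\mathbf{CP}^{n-1}\times\mathbf R)=-n$, we have $(T^n_{\mathbf C}w)(U(1))=w(U(1))-n\,w(L_0)$.

**Lemma 1.** *If $Q=|v_+|^2-|v_-|^2$ on $V_+\oplus V_-$, then $\nu(F+Q,w)=\nu(F,T_{V_-}w)$.*

*Proof.* Push $\phi_w$ forward to $K/\Gamma\times[0,\infty)^2$ by the proper map $(u,|v_+|^2,|v_-|^2)$. The result is a combination of indicators of products $C\times I_+\times I_-$. Here $C$ is a closed simplex of a triangulation of $F$, and each $I_\pm$ is $\{0\}$ or $[0,\infty)$.

Such a product contributes $\Phi_F1_C(0)$ if $I_-=\{0\}$, and zero otherwise. Since $\chi([0,\infty))=0$, this is the same as setting $v_+=0$ and integrating over $v_-$. ∎

### 2.2 Kuranishi models and weights

Let $M$ be a closed, connected, oriented Riemannian three-manifold. Let $\mathcal C$ be the space of $L^2_k$ connections ($k\ge3$) on a bundle with compact structure group, possibly paired with spinors. Let $f_0$ be the Chern-Simons or Chern-Simons-Dirac functional. The gauge group may be extended by constant phase rotations of the spinors.

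We write $\Gamma_c$ for the stabilizer of $c$, $\mathfrak g_c$ for its Lie algebra, and $d_c$ for the infinitesimal gauge action. The slice at $c$ is $c+\ker d_c^*$. Gradients are taken in $L^2$.

Call a gauge invariant function $p$ *tame* if locally $p=\beta(p_1,\dots,p_l)$, where $\beta$ is definable and $C^4$, and the $p_j$ and their gradients $L^2_k\to L^2_k$ are analytic. We consider functionals $f=f_0+p$ on invariant open sets. We call $p$ *small* if $p$, $\nabla p$ and $\nabla^2p$ are small in these norms. Holonomy perturbations made from polynomial class functions are tame, because parallel transport is analytic in the connection.

We also need local examples. On the slice at $x$, take $r=\|c-x\|_{L^2}^2$, or the pairing of $c-x$ with a smooth $\Gamma_x$-invariant vector. If $v$ is the gradient along the slice, the gauge invariant extension has gradient $v-d_x\zeta$, where $\zeta\perp\mathfrak g_x$ solves $d_c^*(v-d_x\zeta)=0$. So these extensions are tame. On a compact set of orbits, the sublevel sets of $r$ form a neighbourhood basis of $x$. Cut-off functions of $r$ therefore give tame partitions of unity near any compact set of orbits.

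The extended Hessian is
$$H_{f,c}=\begin{pmatrix}0&d_c^*\\ d_c&\nabla^2f\end{pmatrix}.\tag{2.6}$$
It is self-adjoint with compact resolvent, since $\nabla^2p$ is bounded on $L^2$ by symmetry and interpolation. We count spectral flow as the net number of eigenvalues which become negative. Suppose that $(f',c')$ is near $(f,c)$, with $c'$ in the slice at $c$. Let $E^-$ be the span of the negative eigenvectors of $H_{f',c'}$ which emerge from $\ker H_{f,c}$.

A *weight* on a set of pairs $(f,c)$ assigns to each pair, gauge equivariantly, a function $w_{f,c}$ on subgroups of $\Gamma_c$. We require that for nearby pairs
$$T_{\mathfrak g_c/\mathfrak g_{c'}}\,w_{f',c'}=T_{E^-}\,w_{f,c}\tag{2.7}$$
on subgroups of $\Gamma_{c'}$. For free actions, a weight with values $\pm1$ is just an orientation.

The rule (2.7) is transitive, by additivity of spectral flow. Weights are therefore sections of a sheaf, and a weight on a compact set extends uniquely as a germ to a neighbourhood. Along a path with constant stabilizer, (2.7) transports a weight by the equivariant spectral flow.

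Now let $x$ be a zero of $\nabla f$. Split $\ker d_x^*=K_x\oplus W_x$ orthogonally, where $K_x$ is the kernel of $\nabla^2f$. For small $u\in K_x$, solve $\Pi_W\nabla f(x+u+v)=0$ for $v=v(u)\in W_x$. The *Kuranishi function* is $F_x(u)=f(x+u+v(u))$. The identity $d_c^*\nabla f=0$ controls the component of $\nabla f$ normal to the slice. On the graph of $v$ it gives
$$\|\nabla f\|\le \mathrm{const}\,|dF_x|.\tag{2.8}$$
Near $x$, the moduli space $\mathcal M_f$ of zeros is therefore $\{dF_x=0\}/\Gamma_x$.

The function $F_x$ is definable. Indeed, $\Pi_W(\nabla f_0+\sum\sigma_j\nabla p_j)=0$ is an analytic Fredholm equation for $(c,\sigma)$. Its solutions locally form a finite dimensional analytic set, and the graph of $v$ is cut out of this set by the definable equations $\sigma_j=\partial_j\beta$.

When $\mathcal M_f$ is compact and carries a weight, we define
$$\nu(x)=\nu(F_x,w_x),\qquad I(f,w)=\int_{\mathcal M_f}\nu\,d\chi.\tag{2.9}$$
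To see that $\nu$ is constructible, we must compare Kuranishi functions at different points. Call a $\Gamma_y$-invariant $C^3$ submanifold $S$ through a zero $y$ a *model* if it satisfies two conditions:

- $T_yS$ is a complement of $\operatorname{im}d_y$ in $\ker\nabla^2f$;
- $\|\nabla f\|\le\mathrm{const}\,|d(f|_S)|$ on $S$.

**Lemma 2.** *For any model $S$, the germs $f|_S$ and $F_y$ are related by an equivariant homeomorphism.*

*Proof.* Move $S$ into the slice at $y$ by gauge transformations. It becomes a graph $y+u+v(u)+\sigma(u)$, where $\sigma\in W_y$ vanishes at $0$ together with its derivative. Let $G(u)$ be the value of $f$ on this graph, and put $R=G-F_y$.

The Hessian is invertible on $W_y$, so $\|\sigma\|\le\mathrm{const}\,|dG|$. The $W_y$-derivative of $f$ vanishes at $\sigma=0$, so
$$R=O(\|\sigma\|^2)=O(|dG|^2),\qquad dR=O(\|\sigma\|^2+\|\sigma\|\,\|d\sigma\|)=o(|dG|).$$
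Thus $G_t=G-tR$ satisfies $|dG_t|\ge|dG|/2$ near $0$, for $0\le t\le1$.

Extend the vector field $R\,\nabla G_t/|\nabla G_t|^2$ by zero over $\{dG=0\}$. It is invariant and continuous, with bounded derivative off that set, and hence Lipschitz. Its flow carries $G$ to $F_y$. ∎

If $f'$ is a small tame perturbation of $f$, the same splitting $K_x\oplus W_x$ gives a reduced function $F'$ on a fixed ball in $K_x$.

**Lemma 3.** *Let $y$ be the zero of $\nabla f'$ corresponding to a critical point $u$ of $F'$. If the ball and the perturbation are small, then $\nu(y)=\Phi_{F'}\phi_{w_x}(u)$.*

*Proof.* Restrict $F'$ to a slice for the $\Gamma_x$-orbit of $u$. The equivariant splitting lemma writes it as $G+Q$. Here $Q$ is the non-degenerate part of the Hessian, and $G$ is the restriction of $F'$ to the submanifold where the derivatives in the non-degenerate directions vanish. By (2.8) this submanifold gives a model at $y$. Lemmas 1 and 2 then yield
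$$\Phi_{F'}\phi_{w_x}(u)=\nu(F'_y,T_{V_-}w_x),$$
where $V_-$ is the negative space of $Q$. By (2.7) it remains to prove
$$E^-\cong\mathfrak g_x/\mathfrak g_y\oplus V_-.\tag{2.10}$$

At a zero, $H$ splits into two blocks. The first has non-zero spectrum $\pm\sqrt{d_y^*d_y}$. The small eigenspaces of $d_y^*d_y$ form a copy of $\mathfrak g_x$, and its kernel is $\mathfrak g_y$. This block contributes $\mathfrak g_x/\mathfrak g_y$.

The second block is $\nabla^2f'$ on $\ker d_y^*$. The span $W'$ of its non-small eigenvectors is close to $W_x$. So $W'$ and $W_x$ are joined by a path of invariant subspaces on which the Hessian is non-degenerate. Their Hessian-orthogonal complements, modulo $\operatorname{im}d_y$, are finite dimensional and carry quadratic forms of constant nullity. The negative spaces at the two ends are therefore isomorphic. One is the small negative eigenspace of this block, and the other is $V_-$. ∎

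### 2.3 Invariance of the weighted Euler number

**Theorem 1.** *Let $f_t$, $0\le t\le1$, be a family of tame perturbations of the Chern-Simons(-Dirac) functional, continuous in the norms above. Suppose that the total zero set is compact modulo gauge transformations and carries a weight $w$. Then $I(f_t,w)$ is independent of $t$.*

*Proof.* It suffices to prove $I(f+p,w)=I(f,w)$ for small $p$, counting only the zeros near $\mathcal M_f$.

Cover $\mathcal M_f$ by finitely many charts $|u|<R_j/2$, centred at zeros $x_j$, such that Lemma 3 applies for $|u|\le R_j$. Let $\varrho_j$ be a subordinate tame partition of unity near $\mathcal M_f$. Add the terms $\varrho_jp$ to $f$ one at a time. At the $j$th step nothing changes outside the $j$th chart.

Let $F'$ and $F''$ be the reduced functions before and after this step. They are defined on a fixed neighbourhood of the critical set of $F_{x_j}$ in the closed ball $|u|\le R_j$. They are $C^1$-close to $F_{x_j}$, and they agree for $|u|$ near $R_j$. Patch both to $F_{x_j}$ with a fixed invariant definable cut-off function, equal to $1$ near that critical set. For small $p$ this creates no critical points.

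Now apply (2.2) to $\phi_{w_{x_j}}1_{\{|u|\le R_j\}}$, once with $F'$ and once with $F''$. The two totals agree, and so do the contributions of the boundary sphere. Hence the interior contributions agree. By Lemma 3, these are the integrals of $\nu$ over the chart before and after the step. ∎

At a non-degenerate zero $K_x=0$, so $\nu(x)=w_x(\Gamma_x)$. Thus $I(f,w)$ equals the weighted count of zeros of any small non-degenerate perturbation.

If there are no reducibles and $w=\pm1$, this count is the regularized Euler number of [2,4]. If in addition $\mathcal M_f$ is a non-degenerate critical manifold, every $F_x$ is constant. We then recover the formula of [3,4] in the form $\sum\pm\chi(\mathcal M_f^{(i)})$, summed over components.

## 3 The Euler Number of $\mathcal A/\mathcal G$ and Flat Connections

Section 3.1 collects the spectral invariants of reducible connections. Section 3.2 assembles them into a weight and defines $Z(M,E)$. Section 3.3 gives three examples.

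### 3.1 Geometry of reducible connections

Let $E$ be a Hermitian bundle of rank two. Let $\mathcal A$ be the space of connections inducing a fixed connection on $\det E$, and $\mathcal G$ the group of gauge transformations of determinant one. We call $A$ *flat* if it is flat on $\operatorname{ad}E$. The moduli space $\mathcal M$ of flat connections is compact.

The stabilizer of $A$ is $\pm1$, $U(1)$ or $SU(2)$. We call $A$ irreducible, abelian or central accordingly. A reducible connection has the form $A_1\oplus A_2$ on $L_1\oplus L_2$. With $L=L_1\otimes L_2^{-1}$, the extended Hessian of the Chern-Simons functional is $H_A=H_{\mathbf R}\oplus H_L$. The first summand does not depend on $A$, and the second is complex linear.

**Lemma 4.** *The spectral flow of $H_A$ between any two reducible connections is even.*

*Proof.* A framing $e_j$ of $TM$ identifies $\Lambda^0\oplus\Lambda^1$ with the quaternions. Then $H_A=H'_A+R\otimes1$, where
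$$H'_A=\sum_j e_j\cdot\big(\nabla^A_{e_j}+\tfrac12\operatorname{div}e_j\big)$$
and $R$ is a fixed endomorphism of $\Lambda^0\oplus\Lambda^1$.

The operator $H'_A$ commutes with right multiplication by $i$, so its spectral flow is even. At a reducible connection, the spectral flow from $H_A$ to $H_A'$ is even on $L$ and independent of $A$ on $\mathbf R$. The contributions from the two ends therefore cancel modulo 2. ∎

Consequently, for any reducible $A_0$, the sign
$$\varepsilon(A)=(-1)^{\mathrm{sf}(A_0,A)+\dim\Gamma_A-\dim\Gamma_{A_0}}\tag{3.1}$$
is gauge invariant and independent of $A_0$. It equals $1$ on reducibles.

For a complex Dirac-type operator write $\xi=\frac12(\eta+\dim_{\mathbf C}\ker)$. By [27], along a path of connections $\xi$ drops by the spectral flow and otherwise varies at a rate proportional to $\int\operatorname{tr}(\dot A\wedge F_A)$. Moreover, for flat $L$ the number $\rho(L)=\eta(H_L)-\eta(H_{\mathbf C})$ is independent of the metric.

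For a flat reducible connection put
$$a(A)=\tfrac12\big(\rho(L)+h^1(L)-h^0(L)\big),\qquad h^i(L)=\dim_{\mathbf C}H^i(M;L).\tag{3.2}$$
At central connections this equals $\frac12(b_1-1)$.

### 3.2 A Casson invariant for all three-manifolds

We define
$$w_A(\pm1)=\varepsilon(A),\qquad w_A(U(1))=a(A),\qquad w_A(SU(2))=b_1/4.\tag{3.3}$$
This is a weight on $\mathcal M$, as we check on each subgroup in turn.

- On $\pm1$, the rule (2.7) follows from (3.1).
- On $U(1)$, it says that $a+h^0$ drops by $\dim_{\mathbf C}E^-$. This holds because $a+h^0$ is $\xi(H_L)$ up to a constant, and $\xi(H_L)$ has no continuous variation along flat connections.
- On $SU(2)$ there is nothing to check, since the central connections form a finite set.

We can therefore set
$$Z(M,E)=\int_{\mathcal M}\nu\,d\chi.\tag{3.4}$$

**Theorem 2.** *The function $\nu$ is independent of the metric, so $Z(M,E)$ depends only on the oriented manifold $M$ and on $E$. For every small non-degenerate tame perturbation,*
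$$Z(M,E)=\sum_{A\ \mathrm{irreducible}}\varepsilon(A)+\sum_{A\ \mathrm{reducible}}w_A(\Gamma_A),\tag{3.5}$$
*where the sums run over perturbed flat connections, and signs and weights are continued by (2.7).*

*Proof.* The notion of a model does not depend on the metric. By Lemma 2, neither does the equivariant topological type of $F_A$.

The number $a(A)$ is metric independent. So is $\varepsilon(A)$: as the metric varies, the kernels of $H_A$ and $H_{\mathbf R}$ have constant dimension, while $H_L$ at $A_0$ is complex linear. This proves the first claim. Equation (3.5) follows from Theorem 1. ∎

For an integral homology sphere the trivial connection has weight zero. Then $Z$ is Taubes' count, which is twice the Casson invariant up to a universal sign [1]. For odd $E$ there are no flat reducibles, and $Z$ is the Euler characteristic of instanton Floer homology with the sign convention (3.1).

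### 3.3 Three examples

In these examples $E$ is trivial.

**Example 1:** $M=S^1\times S^2$. The moduli space is a closed interval of reducibles, and every $F_A$ is constant. Thus $\nu=0$ in the interior and $\nu=\frac14$ at each end. We get $Z=\frac12$, while $\lambda=-\frac1{12}$.

**Example 2:** $M=(S^1\times S^2)\#(S^1\times S^2)$. The moduli space $SU(2)^2/SU(2)$ is a closed three-ball whose boundary consists of the reducibles. Again every $F_A$ is constant. We have $\nu=1$ in the interior and $\nu=\frac12$ on the boundary. Hence $Z=-1+\frac12\cdot2=0=\lambda$, although $\chi(\mathcal M)=1$.

**Example 3:** $M=T^3$. Here $\mathcal M=T^3/\pm1$ and $\chi(\mathcal M)=4$. At abelian points $H_L$ is invertible with symmetric spectrum, so $\nu=0$.

At each of the eight central points, $K_A$ is the space of real $3\times3$ matrices and $F_A$ is a multiple of $\det u$. The Milnor fibre consists of irreducible connections. Its quotient by $SO(3)$ is the set of positive matrices $u^Tu$ with fixed determinant and bounded trace, which is a closed five-ball. So $\nu=\frac34-1$ at each central point. We get $Z=-2$, while $\lambda=1$.

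## 4 Non-abelian Monopoles and the Lescop Invariant

In this section we prove the main result.

**Theorem 3.** *Equation (1.1) holds for every closed, connected, oriented $M$ with $b_1(M)>0$ and every $U(2)$ bundle $E$.*

Section 4.1 introduces a loop of monopole equations, and section 4.2 follows a weight around it. The weight does not return to its initial value. In section 4.3 we evaluate the discrepancy, which Theorem 1 turns into a relation between flat connections and abelian monopoles.

### 4.1 Geometry of the monopole equations

Choose a spin$^c$ structure $\mathfrak s$ such that $\Lambda=c_1(\mathfrak s)+c_1(E)$ is not torsion. Modulo torsion write $\Lambda=2s\gamma$, with $\gamma$ primitive and $s>0$. Choose $h\in H^1(M;\mathbf Z)$ with $\gamma\cdot h=1$. For $k\in H^1(M;\mathbf R)$, let $\hat k$ be $\pm2\pi i$ times its harmonic representative, with a universal sign fixed below.

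Given a spin$^c$ connection $B$, put $B_t=B+t\hat h$. For $E$-valued spinors $\Psi$ define
$$\mathcal L_t(A,\Psi)=CS(A)+\tfrac12\int_M\langle\Psi,D_{B_t,A}\Psi\rangle.\tag{4.1}$$
We use the usual sign conventions, for which the gradient flow is the four-dimensional $PU(2)$ monopole equation. A $U(1)$-valued gauge transformation acting on $\Psi$ alone identifies $\mathcal L_1$ with $\mathcal L_0$.

The quadratic term $\mu(\Psi)$ in the curvature equation satisfies $|\mu(\Psi)|\ge\mathrm{const}\,|\Psi|^2$. The Weitzenböck formula then bounds $\Psi$ and $F_A$ in $L^\infty$ [21]. By Uhlenbeck's theorem, the zero set is compact for $t\in[0,1]$.

We divide by gauge transformations of *constant* determinant. The stabilizers are then the following subgroups of $U(2)$:

- the whole group $U$, when $\Psi=0$ and $A$ is central;
- the diagonal torus $D$, when $\Psi=0$ and $A$ is abelian;
- the centre $C$, when $\Psi=0$ and $A$ is irreducible;
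- $J=\operatorname{diag}(1,U(1))$, when $A=A_1\oplus A_2$ and $\Psi=\psi\neq0$ takes values in $L_1$;
- the trivial group in all other cases.

Formula (3.1), with base point $(A_0,0)$, defines a sign $\varepsilon$ on all configurations. It is gauge invariant and periodic in $t$, by Lemma 4 and because the Dirac operator is complex linear.

*Abelian monopoles.* Every line bundle $L_1$ occurs as a summand of $E$. The $J$-fixed configurations therefore fall into sectors, one for each spin$^c$ structure $\mathfrak t=\mathfrak s\otimes L_1$. Put $\delta=c_1(L)=c_1(\mathfrak t)-\Lambda$.

In each sector, the equations are the Seiberg-Witten equations for $(B_t\otimes A_1,\psi)$, with a closed perturbation of class $\Lambda$ which is independent of $t$. Their solutions thus move according to $A_1(t)=A_1(0)-t\hat h$. The normal directions to a sector are complex, so $\varepsilon$ is also the sign in the abelian theory. We count Seiberg-Witten solutions with this sign, which amounts to a choice of homology orientation.

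Fix the sign in $\hat k$ so that, on adding $\hat k$ to the relevant connection with $k$ integral, the complex spectral flows are
$$\mathrm{sf}(D_{\mathfrak t})=\tfrac12c_1(\mathfrak t)\cdot k,\qquad \mathrm{sf}(H_L)=-2c_1(L)\cdot k.\tag{4.2}$$
These are the indices, on $S^1\times M$, of the two parts of the linearized monopole equations: $\frac18c_1^2$ for the Dirac operator, and $-c_1(L)^2$ for $d^*+d^+$ twisted by $L$.

Call a sector *resonant* if $\delta$ is torsion. These are exactly the sectors containing flat connections. By (4.2), the Dirac operator has non-zero spectral flow around their tori of flat connections. To define a weight we must cut these tori open.

*The cut.* In a resonant sector, let $A^\flat$ be the flat connection for which $A-A^\flat$ is diagonal and coexact. Take the holonomy of $A_1^\flat$ along a loop dual to $\gamma$, and divide it by a fixed square root of the holonomy of $\det E$. Its phase defines $\kappa\in\mathbf R/\mathbf Z$, normalized by
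$$\kappa(A_1+\hat k)=\kappa(A_1)+\gamma\cdot k.$$
Exchanging $L_1$ and $L_2$ reverses the sign of $\kappa$, and $2\kappa=0$ at central connections.

The *cut* is the set $\kappa=\pm\frac14$. Away from it, let $\langle\kappa\rangle\in(-\frac14,\frac14)$ represent $\kappa$ modulo $\frac12$. Let $|\kappa|$ be the distance from $\kappa$ to $0$.

*The perturbation.* Fix a sequence of numbers $\epsilon\to0$. For generic $B$, the standard transversality theorem [28] makes the following solution sets finite and non-degenerate:

- those of the non-resonant sectors, whose counts we call $\overline{SW}(\mathfrak t)$;
- those of the resonant sectors perturbed by $\pm\epsilon\,d\kappa$, whose counts we call $SW^\pm(\mathfrak t)$.

None of these sets contains reducible solutions. In a resonant sector put $\overline{SW}=\frac12(SW^++SW^-)$.

Consider the compact set of connections $A$ which occur in zeros of some $\mathcal L_t$. Near each of its points on the cut, $|\kappa|$ is the restriction to reducibles of an invariant affine function on the slice. Patch these functions with a tame partition of unity. This gives a tame function $p(A)$, supported near the cut, which equals $|\kappa|$ on reducibles close to the cut.

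We work with $f_t=\mathcal L_t+\epsilon p$ near the original zero set, for a small $\epsilon$ in our sequence. Its $J$-fixed zeros near $\kappa=\pm\frac14$ are solutions of the equations defining $SW^\pm$. In particular, no reducible zero with $\Psi=0$ lies on the cut.

Along each of the solutions counted by $SW^\pm$, $\kappa$ decreases with unit speed. So each crosses $\kappa=\pm\frac14$ exactly once per period. After shifting the origin of $t$, we may assume that there is no crossing at $t=0$.

### 4.2 Weights along the loop

For flat $A$ put $n=2st-\xi(D_{B_t,A})$. For flat reducible $A$ off the cut, put
$$
\begin{aligned}
n_1&=st+s\langle\kappa\rangle-\xi(D_{B_t,A_1}),\\
n_2&=st-s\langle\kappa\rangle-\xi(D_{B_t,A_2}),\\
m&=\tfrac12(b_1-1)-a(A).
\end{aligned}\tag{4.3}
$$
Then $n=n_1+n_2$. At central connections $n_1=n_2$ and $m=0$.

These numbers change only by spectral flow. Indeed, along flat reducibles the continuous variation of $\xi(D_{B_t,A_1})$ is a one-form with constant coefficients, and (4.2) shows that it is $s(dt+d\kappa)$. The same argument applies to $A_2$. For $D_{B_t,A}$ the variation is $2s\,dt$, because $\dot A$ is traceless while the curvature is central.

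Let $\mathbf C_1$ and $\mathbf C_2$ be the coordinate lines of the standard representation $\mathbf C^2$. Let $\ell$ be any function on our five classes of subgroups. At a flat configuration $(A,0)$ define
$$
w[\ell]=\begin{cases}
\varepsilon(A)\,T_{\mathbf C}^{\,n}\,\ell,&A\text{ irreducible},\\
T_{\mathbf C_1}^{\,n_1}T_{\mathbf C_2}^{\,n_2}T_{\mathbf C_1\otimes\overline{\mathbf C}_2}^{\,m}\,\ell,&A\text{ abelian},\\
T_{\mathbf C^2}^{\,n_1}\,\ell,&A\text{ central}.
\end{cases}\tag{4.4}
$$
By the previous paragraph this obeys (2.7). We extend it as follows.

- At irreducible $(A,0)$ near $\mathcal M$, continue $n$ and $\varepsilon$ by spectral flow. Neither is affected by the cut.
- In a resonant sector off the cut, transport the weight along the straight segments from $(A^\flat,0)$ to $(A,0)$ to $(A,\psi)$.
- At configurations with trivial stabilizer, use $\varepsilon\,\ell(1)$.
- At a non-resonant monopole, start with $\varepsilon\,\ell$ at $t=0$ and transport it along the trajectory.

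Homotopy invariance of spectral flow makes these prescriptions compatible wherever they meet. Finally, transport the result from $\mathcal L_t$ to $f_t$ at each fixed configuration. This gives a weight on the zeros of $f_t$ away from the crossings. Its integral $I_t[\ell]$ is linear in $\ell$.

Write $e_1,e_J,e_C,e_D,e_U$ for the indicator functions of the five classes. At a zero $x$ with stabilizer $J$ we have $w[e_1]=\varepsilon\,T^q_{\mathbf C}e_1$ for some real $q$, so that
$$w(1)=\varepsilon,\qquad w(J)=-\varepsilon q.\tag{4.5}$$
Suppose that $x$ is non-degenerate within its sector. Then $J$ fixes only the origin of $K_x$. Increasing $q$ by $d$ therefore changes $\nu(x)$ by $-\varepsilon d$ and changes nothing else. We now compute $I_1[e_1]$ in two ways.

*First computation.* By Theorem 1, $I_t[e_1]$ changes only at the crossings, and there only because $\langle\kappa\rangle$ jumps. It jumps from $-\frac14$ to $\frac14$. Since $J$ acts trivially on $\mathbf C_1$, the exponent $q$ jumps as $n_2$ does, by $-s/2$. Each crossing thus contributes $\varepsilon s/2$, and
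$$I_1[e_1]=I_0[e_1]+s\sum_{\rm resonant}\overline{SW}(\mathfrak t).\tag{4.6}$$

*Second computation.* Identify $f_1$ with $f_0$. By (4.3), $n_1$ and $n_2$ have increased by $s$, and $n$ has increased by $2s$. So $w[e_1]$ has become $w[T^s_{\mathbf C^2}e_1]$, except at the non-resonant monopoles.

At such a monopole, the normal operator is $D_{B_t,A_2}\oplus H_L$ up to lower order terms. Over one period $B_t\otimes A_2$ moves by $2\hat h$, and the connection on $L$ moves by $-2\hat h$. By (4.2), $q$ has increased by $(\Lambda-\delta)\cdot h+4\delta\cdot h$ instead of $s$. Therefore
$$I_1[e_1]=I_0[T^s_{\mathbf C^2}e_1]-\sum_{\text{non-resonant}}\overline{SW}(\mathfrak t)\big((\Lambda+3\delta)\cdot h-s\big).\tag{4.7}$$

### 4.3 Evaluation of the Euler number

For a positive integer $s$, the value of $T^s_{\mathbf C^2}e_1$ on a subgroup is the Euler characteristic of the space of its free orbits in $(\mathbf C^2)^s$. For $J$, $C$ and $D$ these values are $-s$, $-2s$ and $s^2$. For $U$ the free orbits form an $\mathbf R^4$-bundle over the Grassmannian of planes in $\mathbf C^s$, which gives $\binom s2$. Since the dependence on $s$ is polynomial, for every $s$
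$$T^s_{\mathbf C^2}e_1=e_1-s\,e_J-2s\big(e_C+\tfrac14e_U\big)+\tfrac12s^2\big(2e_D+e_U\big).\tag{4.8}$$

*The flat connections.* Suppose that $\ell$ vanishes on the trivial group and on $J$. Then $\phi_{w[\ell]}$ is supported on $\Psi=0$, and the spinor factors in (4.4) act trivially. So $I_0[\ell]$ is an integral for the functional $CS+\epsilon p$ on $\mathcal A$, and by Theorem 1 we may drop $p$.

For $\ell=e_C+\frac12(b_1-1)e_D+\frac14b_1e_U$ we obtain the weight (3.3), and hence $Z(M,E)$.

For $\ell=2e_D+e_U$, the function $\phi_{w[\ell]}$ is supported on the reducibles, where the Kuranishi functions are constant. Thus $\nu$ is $2$ at abelian connections and $1$ at central ones. Its integral is the Euler characteristic of the space of flat ordered splittings. This space is a union of $b_1$-dimensional tori, so the integral vanishes. Subtracting a multiple of this case from the previous one gives
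$$I_0[2e_D+e_U]=0,\qquad I_0\big[e_C+\tfrac14e_U\big]=Z(M,E).\tag{4.9}$$

*The abelian monopoles.* We claim that
$$I_0[e_J]=\sum_{\mathfrak t}\overline{SW}(\mathfrak t).\tag{4.10}$$
Give each abelian sector the weight $w'(1)=\varepsilon$, $w'(U(1))=-\varepsilon n_1$, with $\varepsilon$ and $n_1$ continued by spectral flow. From (2.5) one finds that $w[e_J]$ vanishes on the trivial group and on $C$, and that
$$w[e_J](J)=\varepsilon,\qquad w[e_J](D)=-\varepsilon(n_1+n_2),\qquad w[e_J](U)=-n_1.$$

The map from the abelian sectors to the full orbit space is one-to-one over orbits of types $J$ and $U$. It is two-to-one over orbits of type $D$, where the two orderings exchange $n_1$ and $n_2$. Hence, in every Kuranishi chart, $\phi_{w[e_J]}$ is the push-forward of $\phi_{w'}$.

The Kuranishi functions of a sector are the restrictions of the full ones to $J$-fixed subspaces. Since $\Phi$ commutes with proper push-forward, $I_0[e_J]$ is the sum over sectors of the abelian integrals with weight $w'$. A non-resonant sector contributes $\overline{SW}(\mathfrak t)$ by definition.

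In a resonant sector, define $w^+$ by replacing $\langle\kappa\rangle$ in $n_1$ with the lift of $\kappa$ to $(-\frac34,\frac14)$. Define $w^-$ in the same way, using the lift to $(-\frac14,\frac34)$. Then $w'=\frac12(w^++w^-)$.

The weight $w^\pm$ is defined on the whole complement of $\kappa=\pm\frac14$. On that complement, deform $p$ linearly to $\pm\kappa$. Near $\kappa=\pm\frac14$ the equations do not change, so the zero set stays compact. By Theorem 1 the integral with weight $w^\pm$ is $SW^\pm(\mathfrak t)$. Averaging the two proves (4.10).

Combining (4.6)–(4.10) and substituting $\delta=c_1(\mathfrak t)-\Lambda$, we arrive at
$$2s\,Z(M,E)+\sum_{\mathfrak t}\overline{SW}(\mathfrak t)\,\big(3c_1(\mathfrak t)\cdot h-4s\big)=0.\tag{4.11}$$
It remains to insert known facts about the abelian invariants. Let $\Delta$ be the symmetrized Alexander polynomial of $M$.

*The case $b_1\ge2$.* The counts $\overline{SW}=SW$ are independent of the perturbation and invariant under conjugation of $\mathfrak t$ [28]. The terms containing $c_1(\mathfrak t)$ in (4.11) therefore cancel, and $Z=2\sum SW(\mathfrak t)$.

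The theorem of Meng and Taubes [29] gives $\sum SW(\mathfrak t)=\pm\Delta(1,\dots,1)$. Lescop's formulae give $\Delta(1,\dots,1)=\pm\lambda(M)$ ([6]; see also [10, section 2.3]). This proves the first line of (1.1).

*The case $b_1=1$.* Write $c_1(\mathfrak t)\cdot h=2j$. Let $SW^0$ be the invariant for small perturbations, which is symmetric under conjugation. For $j>0$, the count changes by $\alpha j$ when the perturbation class moves from zero past $c_1(\mathfrak t)$. Here $\alpha=\pm1$ is a universal sign. For $j=0$ there is no wall-crossing [28,29].

If $E$ is odd, take $s=\frac12$. Then $\overline{SW}=SW^0$, and (4.11) gives $Z=2\sum SW^0$.

If $E$ is even, take $s=1$. Then $\overline{SW}=SW^0+\alpha/2$ in the $\tau$ sectors with $j=1$, and $\overline{SW}=SW^0$ in all others. Now (4.11) gives
$$Z=2\sum SW^0-\alpha\tau/2.$$
For $S^1\times S^2$, positive scalar curvature gives $SW^0=0$, while Example 1 gives $Z=\frac12$. Hence $\alpha=-1$.

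Normalize $\Delta(1)=\tau$. The theorem of Meng and Taubes now reads
$$\sum_{\mathfrak t}SW^0(\mathfrak t)\,z^j-\frac{\tau z}{(1-z)^2}=\pm\frac{z\,\Delta(z)}{(1-z)^2}.$$
The double pole at $z=1$ forces the minus sign. Letting $z\to1$, we find $\sum SW^0=-\frac12\Delta''(1)$. Finally, $\lambda(M)=\frac12\Delta''(1)-\tau/12$ by [6, section 1.5]. This gives the last two lines of (1.1) and completes the proof of Theorem 3. ∎

Examples 2 and 3 were not used in the proof, and both agree with (1.1). For odd bundles with $b_1=1$, the formula agrees with [11], including the sign. For $b_1\ge2$, the arXiv version of [11] has an additional factor $\tau$. A test case is $T^3\#L(p,q)$ with a bundle that is odd on $T^3$. Here $\lambda=p$, and Scaduto's calculation [30, Corollary 1.4] gives Floer Euler characteristic $\pm2p$, as (1.1) requires.

## References

1. C.H. Taubes, *Casson's invariant and gauge theory*, J. Diff. Geom. 31 (1990) 547.
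2. M.F. Atiyah, L. Jeffrey, *Topological Lagrangians and cohomology*, J. Geom. Phys. 7 (1990) 119.
3. M. Blau, G. Thompson, *N=2 topological gauge theory, the Euler characteristic of moduli spaces, and the Casson invariant*, Commun. Math. Phys. 152 (1993) 41.
4. M. Blau, *The Mathai-Quillen formalism and topological field theory*, NIKHEF-H/92-07 (1992).
5. N. Habegger, G. Thompson, *The universal perturbative quantum 3-manifold invariant, Rozansky-Witten invariants, and the generalized Casson invariant*, math/9911049.
6. C. Lescop, *Global Surgery Formula for the Casson-Walker Invariant*, Ann. Math. Studies 140 (1996).
7. K. Walker, *An Extension of Casson's Invariant*, Ann. Math. Studies 126 (1992).
8. L. Rozansky, E. Witten, *Hyper-Kähler geometry and invariants of three-manifolds*, Selecta Math. 3 (1997) 401.
9. M. Mariño, G. Moore, *3-manifold topology and the Donaldson-Witten partition function*, Nucl. Phys. B547 (1999) 569.
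10. M. Blau, G. Thompson, *On the relationship between the Rozansky-Witten and the 3-dimensional Seiberg-Witten invariants*, hep-th/0006244.
11. P. Poudel, *Lescop's invariant and gauge theory*, arXiv:1304.3070.
12. A. Daemi, M. Miller Eismeier, *Instantons and rational homology spheres*, arXiv:2210.14071.
13. H. Boden, C. Herald, *The SU(3) Casson invariant for integral homology 3-spheres*, J. Diff. Geom. 50 (1998) 147.
14. S. Bai, B. Zhang, *Equivariant Cerf theory and perturbative SU(n) Casson invariants*, arXiv:2009.01118.
15. S. Cappell, R. Lee, E. Miller, *A symplectic geometry approach to generalized Casson's invariants of 3-manifolds*, Bull. AMS 22 (1990) 269.
16. K. Behrend, *Donaldson-Thomas type invariants via microlocal geometry*, Ann. Math. 170 (2009) 1307.
17. D. Joyce, Y. Song, *A theory of generalized Donaldson-Thomas invariants*, Mem. AMS 217 (2012).
18. M. Abouzaid, C. Manolescu, *A sheaf-theoretic model for SL(2,C) Floer homology*, J. Eur. Math. Soc. 22 (2020).
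19. T. tom Dieck, *Transformation Groups*, de Gruyter (1987), chapter IV.
20. V. Pidstrigach, A. Tyurin, *Localisation of the Donaldson's invariants along Seiberg-Witten classes*, dg-ga/9507004.
21. P. Feehan, T. Leness, *PU(2) monopoles I: regularity, Uhlenbeck compactness, and transversality*, J. Diff. Geom. 49 (1998) 265.
22. S.K. Donaldson, *Topological field theories and formulae of Casson and Meng-Taubes*, math/9911248.
23. Y. Lim, *A non-abelian Seiberg-Witten invariant for integral homology 3-spheres*, math/0310401.
24. A. Doan, T. Walpuski, *On the existence of harmonic $\mathbf Z_2$ spinors*, J. Diff. Geom. 117 (2021).
25. M. Kashiwara, P. Schapira, *Sheaves on Manifolds*, Springer (1990); J. Schürmann, *Topology of Singular Spaces and Constructible Sheaves*, Birkhäuser (2003).
26. M. Coste, *An Introduction to O-minimal Geometry*, Pisa (2000), chapter 4.
27. M.F. Atiyah, V.K. Patodi, I.M. Singer, *Spectral asymmetry and Riemannian geometry I–III*, Math. Proc. Camb. Phil. Soc. 77–79 (1975–76).
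28. Y. Lim, *Seiberg-Witten invariants for 3-manifolds in the case $b_1=0$ or $1$*, Pacific J. Math. 195 (2000); P. Kronheimer, T. Mrowka, *Monopoles and Three-Manifolds*, Cambridge (2007).
29. G. Meng, C.H. Taubes, *SW = Milnor torsion*, Math. Res. Lett. 3 (1996) 661.
30. C. Scaduto, *Instantons and odd Khovanov homology*, arXiv:1401.2093.
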